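\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rhobar}{\overline{\rho}}

\begin{document}
\title[Modularity over totally real quartic fields]{A short proof of modularity for elliptic curves over totally real quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

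\begin{abstract}
We give a short proof, without computer calculation, of Box's theorem on the modularity of elliptic curves over totally real quartic fields not containing $\sqrt{5}$. In place of quartic points on modular curves we use one Prym variety, which allows a recent prime switch of OpenAI to be run over a totally real field. The proof works in every degree.
\end{abstract}
\maketitle

\section{Introduction}

Elliptic curves over $\Q$ are modular by the work of Wiles \cite{wiles}, Taylor--Wiles \cite{taylorwiles} and Breuil--Conrad--Diamond--Taylor \cite{bcdt}. This was first extended to totally real fields one degree at a time, at a rapidly growing computational cost. Here we reprove the quartic case by an argument that can be checked by hand.

An elliptic curve $E$ over a totally real field $K$ is called \emph{modular} if some Hilbert newform $\mathfrak{f}$ over $K$ of parallel weight 2 satisfies $a_v(\mathfrak{f})=a_v(E)$ for almost all primes $v$. The Hecke eigenvalues of $\mathfrak{f}$ are then rational, and the $\ell$-adic representations of $\mathfrak{f}$ and $E$ are isomorphic for every $\ell$. By local--global compatibility \cite{carayol,taylor}, the level of $\mathfrak{f}$ is the conductor of $E$.

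Real quadratic fields were settled by Freitas, Le Hung and Siksek \cite{freitas}, and totally real cubic fields by Derickx, Najman and Siksek \cite{derickx}. Box \cite{box} then proved the following.

\begin{theorem}[Box]\label{mainthm}
If $K$ is a totally real field with $[K:\Q]=4$ and $\sqrt{5}\notin K$, then all elliptic curves over $K$ are modular.
\end{theorem}

These three papers apply modularity lifting theorems at 3, 5 and 7, and then find the points of low degree on the modular curves that parametrise the exceptions. Box has four such curves, of genus up to 153, and treats them in \texttt{Magma} using Mordell--Weil groups, symmetric Chabauty and sieving. We lift at a large prime $p$ instead, so that there are no exceptions to find. The hypotheses on the degree and on $\sqrt{5}$ then play no role, and we obtain Theorem \ref{mainthm} as a special case of the next statement.

\begin{theorem}\label{generalthm}
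All elliptic curves over totally real number fields are modular.
\end{theorem}

The difficulty is now to show that $E[p]$ is modular. A way to do this was found by OpenAI \cite{openai}, in proving modularity over imaginary quadratic fields. One takes a cyclic cover of $E$ of degree $3p$ with two branch points, and passes modularity along the pieces of its cohomology cut out by characters of orders $3$, $3p$, $p$ and $1$. The covers, this chain of congruences, and the homology basis and monodromy matrices of Theorem \ref{curvethm} are all due to \cite{openai}. Behind them lie the curves with real multiplication of Tautz--Top--Verberkmoes \cite{ttv}, Mestre \cite{mestre} and Ellenberg \cite{ellenberg}, and the chains of congruences of Darmon \cite{darmon}.

Our contribution is to shorten that argument in two ways.
\begin{itemize}
\item We replace the Jacobian of the cover by a Prym variety, whose homology is free of rank 2 over the real subring of the group ring. All four representations, and the congruences between them, then come from a single representation over a \emph{totally real} field. The lifting theorem available there has no reduction types to match and no genericity condition. This removes the lifting theorem over CM fields \cite{cn}, the local control of toric ranks and Newton slopes, and the restriction of scalars used in \cite{openai}.
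\item We use no singular fibres. The two semistable degenerations of \cite{openai} are replaced by one formula in the Weierstrass $\sigma$-function and the rotation of a disc.
\end{itemize}
No result of \cite{box} or \cite{openai} is assumed. Nor do we need the residually dihedral lifting theorems or the modularity of $\Q$-curves, on which \cite{box} relies.

We claim no priority for Theorem \ref{generalthm}: a recent article of Le Hung on modularity over totally real fields is reported in \cite[Remark 1.1]{mpv}. We have not been able to consult that article. The comparison above is therefore with \cite{box} and \cite{openai} only, and some of our shortcuts may also occur in Le Hung's work.

\subsection{Abelian varieties with real multiplication}\label{rmsec}
Number fields are taken inside $\overline{\Q}\subset\CC$, and we fix an embedding $\overline{\Q}\to\overline{\Q}_\ell$ for each prime $\ell$. We write $G_F=\mathrm{Gal}(\overline{\Q}/F)$ and $\zeta_n=e^{2\pi i/n}$, and $\mu_n$ is the group of $n$-th roots of unity.

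Let $n\geq 3$ be odd and let $G=\langle g\rangle$ be cyclic of order $n$. Denote by $r\mapsto r^*$ the involution of $\Z[G]$ with $g^*=g^{-1}$. Its fixed ring is
\[
R_n=\Z[g+g^{-1}]\subset \Z[G].
\]
Each $\zeta\in\mu_n$ gives a homomorphism $\chi_\zeta\colon R_n\to\overline{\Z}$ with $\chi_\zeta(g+g^{-1})=\zeta+\zeta^{-1}$. The algebra $R_n\otimes\overline{\Q}$ is a product of copies of $\overline{\Q}$, and the $\chi_\zeta=\chi_{\zeta^{-1}}$ are its projections. Let $e_\zeta$ be the idempotent belonging to $\chi_\zeta$.

\begin{definition}
An \emph{$R_n$-variety} over a number field $F$ is a polarised abelian variety $A/F$ on which $R_n$ acts by self-adjoint endomorphisms defined over $F$, in such a way that $H_1(A(\CC),\Z)$ is free of rank 2 over $R_n$.
\end{definition}

After choosing a basis, the Tate module $T_\ell A$ gives a homomorphism $G_F\to\GL_2(R_n\otimes\Z_\ell)$. Applying $\chi_\zeta$, and then reducing, we obtain
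\[
\rho_{\zeta,\ell}\colon G_F\to\GL_2(\overline{\Z}_\ell)\quad\text{and}\quad \rhobar_{\zeta,\ell}\colon G_F\to\GL_2(\overline{\F}_\ell).
\]
An $\ell$-th root of unity reduces to 1 in $\overline{\F}_\ell$, so
\begin{equation}\label{congruence}
\rhobar_{\zeta,\ell}=\rhobar_{\zeta',\ell}\quad\text{whenever } \zeta'/\zeta\in\mu_\ell.
\end{equation}

We say that a continuous representation $G_F\to\GL_2(\overline{\Z}_\ell)$ has \emph{weight 2} if it is unramified almost everywhere, has cyclotomic determinant, and is potentially semistable at each $v\mid\ell$, with Hodge--Tate weights $\{0,1\}$ at every embedding $F_v\to\overline{\Q}_\ell$. Here the cyclotomic character has Hodge--Tate weight 1.

\begin{lemma}\label{systemlemma}
Each $\rho_{\zeta,\ell}$ has weight 2. If $v\nmid\ell$ is a prime of good reduction for $A$, then $a_v(\zeta)=\mathrm{tr}\,\rho_{\zeta,\ell}(\mathrm{Frob}_v)$ lies in $\overline{\Q}$ and does not depend on $\ell$.
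\end{lemma}
\begin{proof}
Over $\overline{\Q}_\ell$, the representation $\rho_{\zeta,\ell}$ is the summand $e_\zeta V$ of $V=T_\ell A\otimes\overline{\Q}_\ell$. As $R_n$ is self-adjoint, distinct summands are orthogonal for the Weil pairing. The pairing is therefore non-degenerate on each of them, and the determinant is cyclotomic. Like $V$, each summand is unramified almost everywhere and potentially semistable above $\ell$, with weights in $\{0,1\}$. The determinant forces the two weights at each embedding to have sum 1.

For $r\in R_n$, the trace of $r\,\mathrm{Frob}_v$ on $V$ is the trace of an endomorphism of the reduction of $A$, so it is an integer independent of $\ell$. By linearity, the trace of $e_\zeta\mathrm{Frob}_v$ is algebraic and independent of $\ell$.
\end{proof}

When $F$ is totally real and $A$ is understood, we call $\zeta$ \emph{modular} if almost all of the $a_v(\zeta)$ are the Hecke eigenvalues of one Hilbert newform over $F$ of parallel weight 2.

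\subsection{Modularity lifting and the prime switch}\label{liftsec}
We call a representation $G_F\to\GL_2(\overline{\F}_\ell)$ \emph{large} if its restriction to $G_{F(\mu_\ell)}$ is irreducible. We use the following known results.

\begin{theorem}\label{liftthm}
Let $F$ be a totally real field.
\begin{itemize}
\item[(i)] Let $\ell\neq 2,5$ be prime, and let $\rho\colon G_F\to\GL_2(\overline{\Z}_\ell)$ have weight 2. If $\rhobar$ is large and arises from a Hilbert newform of parallel weight 2, then $\rho$ arises from such a newform.
\item[(ii)] An elliptic curve over $F$ whose mod 5 representation is large is modular.
\item[(iii)] An elliptic curve $E/F$ without CM is modular if it becomes modular over a finite abelian totally real extension $F'/F$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is the theorem of Breuil and Diamond \cite[Th\'eor\`eme 3.2.2]{bd}, applied with the determinant and local types of $\rho$ itself. It builds on work of Kisin, Gee and Barnet-Lamb--Gee--Geraghty. See \cite[Section 2]{freitas} for this use of it, and \cite[Theorem 2.4]{mpv} for the formulation above. Part (ii) is the case $p=5$ of \cite[Theorem 3]{freitas}, which comes from the Langlands--Tunnell theorem and Wiles's 3--5 switch.

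Part (iii) is cyclic descent \cite{langlands}. By induction we may assume that $F'/F$ has prime degree. The newform of $E_{F'}$ is $\mathrm{Gal}(F'/F)$-invariant by strong multiplicity one, so it is the base change of a newform $\mathfrak{f}$ over $F$ of parallel weight 2. The $\ell$-adic representations of $\mathfrak{f}$ and $E$ agree on $G_{F'}$ and are absolutely irreducible there. They thus differ by a character of $\mathrm{Gal}(F'/F)$, and $E$ corresponds to a twist of $\mathfrak{f}$.
\end{proof}

\begin{corollary}\label{stepcor}
Consider an $R_n$-variety over a totally real field, a prime $\ell\neq 2,5$, and $\zeta,\zeta'\in\mu_n$ with $\zeta'/\zeta\in\mu_\ell$. If $\zeta$ is modular and $\rhobar_{\zeta',\ell}$ is large, then $\zeta'$ is modular.
\end{corollary}
\begin{proof}
By (\ref{congruence}), $\rhobar_{\zeta',\ell}$ arises from the newform of $\zeta$. By Lemma \ref{systemlemma}, we can apply Theorem \ref{liftthm} (i) to $\rho_{\zeta',\ell}$.
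\end{proof}

All the geometry that we need is contained in the next theorem, which is proved in Sections \ref{curvesec} and \ref{prymsec}.

\begin{theorem}\label{prymthm}
Let $E$ be an elliptic curve over a totally real field $K$, and let $n\geq 3$ be odd. There exist a finite abelian totally real extension $F/K$ and an $R_n$-variety $A/F$ such that
\begin{itemize}
\item[(i)] for every prime $\ell$, $\rho_{1,\ell}$ is the representation of $G_F$ on $T_\ell E$, and
\item[(ii)] $\rhobar_{\zeta,\ell}$ is large for every prime $\ell\mid 5n$ and every $\zeta\in\mu_n$ whose image in $\overline{\F}_\ell$ is not 1.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{generalthm}]
Let $E$ be an elliptic curve over a totally real field $K$. If $E$ has CM, it is modular by automorphic induction of its Hecke character \cite[Proposition 12.1]{jl}. Otherwise, Serre's open image theorem \cite{serre} provides a prime $p\geq 7$ for which $G_K\to\mathrm{Aut}(E[p])$ is surjective. Take $F$ and $A$ as in Theorem \ref{prymthm} with $n=3p$, and let $\omega,\xi\in\mu_n$ have orders 3 and $p$.

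We first show that $\omega$ is modular. As $\chi_\omega$ takes values in $\Z$, we have $Ne_\omega\in R_n$ for some integer $N\geq 1$. The abelian subvariety $E'=(Ne_\omega)A$ is defined over $F$, and its $\ell$-adic representation is $\rho_{\omega,\ell}$ over $\overline{\Q}_\ell$. In particular, $E'$ is an elliptic curve. By Theorem \ref{prymthm} (ii), $\rhobar_{\omega,5}$ is large, and by Brauer--Nesbitt so is $E'[5]$. Theorem \ref{liftthm} (ii) shows that $E'$, and hence $\omega$, is modular.

We now apply Corollary \ref{stepcor} along the three solid arrows below, each labelled by its prime $\ell$.
\[
\begin{tikzcd}
\omega \arrow[r,"p"] \arrow[d,dashed,no head,"3"'] & \omega\xi \arrow[d,"3"]\\
1 & \xi \arrow[l,"p"]
\end{tikzcd}
\]
The representations $\rhobar_{\omega\xi,p}$ and $\rhobar_{\xi,3}$ are large by Theorem \ref{prymthm} (ii). Since $F(\mu_p)/K$ is abelian, the image of $G_{F(\mu_p)}$ in $\mathrm{Aut}(E[p])$ contains the commutator subgroup $\SL_2(\F_p)$, so $\rhobar_{1,p}$ is large too. Hence $\omega\xi$, $\xi$ and $1$ are modular in turn. Thus $E$ is modular over $F$, and by Theorem \ref{liftthm} (iii) over $K$.
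\end{proof}

\begin{remark}
The dashed side of the square is also a congruence. It cannot be used when $E[3]$ fails to be large, as happens for the curves studied in \cite{box}. This is the reason for going round the other three sides.
\end{remark}

\subsection{Overview}
Section \ref{curvesec} attaches a cyclic cover $C_Q\to E$ to a point $Q$ of $E$, and determines its homology and two monodromy operators. In Section \ref{prymsec} we pass to the Prym variety $A_Q$ and choose $Q$ by Hilbert's irreducibility theorem. From here on, $E/K$ and $n$ are as in Theorem \ref{prymthm}.

\section{The curve $C_Q$}\label{curvesec}
Let $U=E\setminus E[2n]$. For a point $Q$ of $U$, the divisor below has degree 0, sums to $O$ in $E$, and does not involve $O$. There is therefore a unique function $f_Q$ on $E$ with
\[
\mathrm{div}(f_Q)=(nQ)-(-nQ)-n\,(Q)+n\,(-Q),\qquad f_Q(O)=1.
\]
Uniqueness gives $f_Q(-Z)=f_Q(Z)^{-1}$. We define $C_Q$ to be the smooth projective curve
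\[
C_Q:\; z^n=f_Q(Z),
\]
with its projection $\pi\colon C_Q\to E$. This cover is totally ramified over the two points $\pm nQ$ and unramified elsewhere, so $C_Q$ is geometrically connected of genus $n$. It has automorphisms
\[
g(Z,z)=(Z,\zeta_nz)\quad\text{and}\quad \iota(Z,z)=(-Z,z^{-1}),
\]
which satisfy $\iota^2=1$ and $\iota g=g^{-1}\iota$. Over $\CC$, the local monodromies of $\pi$ at $nQ$ and $-nQ$ are $g$ and $g^{-1}$.

\begin{theorem}\label{curvethm}
The curves $C_Q$ are the fibres of a smooth proper family $\mathcal{C}\to U$ defined over $K$. For every $Q\in U(\CC)$, the $\Z[G]$-module $H_1(C_Q(\CC),\Z)$ has a basis $a,b$ such that
\begin{itemize}
\item[(i)] $\iota a=-a$ and $\iota b=-b$,
\item[(ii)] $\pi_*a$ and $\pi_*b$ form a basis of $H_1(E(\CC),\Z)$, and
\item[(iii)] the image of $\pi_1(U(\CC),Q)$ in $\GL_2(\Z[G])$ contains
\[
\begin{pmatrix}1&c\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad\text{where } c=2-g-g^{-1}.
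\]
\end{itemize}
\end{theorem}

The three subsections below prove this.

\subsection{A smooth model}
Taking for $Q$ the generic point of $U$ gives a rational function $f$ on $E\times U$, defined over $K$. Write $\Gamma_k$ for the graph $Z=kQ$. Apart from possible vertical fibres, the divisor of $f$ is $\Gamma_n-\Gamma_{-n}-n\Gamma_1+n\Gamma_{-1}$. No fibre occurs, because $f=1$ on the section $Z=O$, which meets every fibre and none of these graphs. In particular, $f$ restricts to $f_Q$ on each fibre.

Let $\mathcal{C}$ be the normalisation of $E\times U$ in the extension $z^n=f$. The graphs $\Gamma_n$ and $\Gamma_{-n}$ are disjoint over $U$. Locally on $E\times U$, and up to $n$-th powers, $f^{\pm1}$ is thus either a unit or a local equation for one of them. In both cases, adjoining an $n$-th root gives a scheme smooth over $U$. Hence $\mathcal{C}\to U$ is smooth and proper, with fibres $C_Q$.

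Over $\CC$, the maps $g$, $\iota$ and $\pi$ are defined on the whole family, so they commute with parallel transport. As $U(\CC)$ is connected, it is enough to find $a$ and $b$ for one $Q$.

\subsection{A basis for the homology}
Write $E(\CC)=\CC/\Lambda$, and let $u,q\in\CC$ represent $Z$ and $Q$. In terms of the Weierstrass $\sigma$-function of $\Lambda$,
\begin{equation}\label{sigma}
f_Q(Z)=\frac{\sigma(u-nq)}{\sigma(u+nq)}\left(\frac{\sigma(u+q)}{\sigma(u-q)}\right)^{n}.
\end{equation}
Indeed, the right-hand side is elliptic in $u$ with the correct divisor, and its value at $u=0$ is $(-1)^{n+1}=1$.

Use a basis of $\Lambda$ to identify $\CC$ with $\RR^2$ and $\Lambda$ with $\Z^2$, and let $S$ be the open square $(-\frac12,\frac12)^2$. Its horizontal and vertical sides map to circles $\alpha$ and $\beta$ in $E(\CC)$. These cross once and, once oriented, form a basis of $H_1(E(\CC),\Z)$.

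For $q\in\frac1nS$, the points $\pm q$ and $\pm nq$ lie in $S$. The right-hand side of (\ref{sigma}) is therefore a continuous function
\[
(\alpha\cup\beta)\times\tfrac1nS\longrightarrow\CC^\times,
\]
and it equals 1 when $q=0$. Since $\frac1nS$ is convex, this function has a unique continuous $n$-th root $z(Z,q)$ with $z(Z,0)=1$. By uniqueness, $z(-Z,q)=z(Z,q)^{-1}$.

Let $U_0=\frac1nS\setminus\{0\}$, a connected open subset of $U(\CC)$. For $Q\in U_0$, the map $Z\mapsto(Z,z(Z,q))$ lifts $\alpha$ and $\beta$ to loops $a$ and $b$ on $C_Q$, which vary continuously with $Q$. They satisfy (ii) by construction. They satisfy (i) because $Z\mapsto -Z$ maps each of $\alpha$ and $\beta$ to itself, reversing its orientation.

The loops $a$ and $b$ cross once, and the $n$ translates $g^i(a\cup b)$ are pairwise disjoint. The $2n$ classes $g^ia$, $g^ib$ thus have a unimodular intersection matrix. As $C_Q$ has genus $n$, they are a $\Z$-basis of its homology. In other words, $a,b$ is a $\Z[G]$-basis.

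\subsection{The monodromy}
Consider the 2-torsion point $m=(\frac12,0)$, which lies on $\beta$. For $0\leq s\leq 1$, define points of $\RR^2$ by
\[
P_s=m-\tfrac1{10}(\cos 2\pi s,\sin 2\pi s),\qquad Q_s=P_s/n.
\]
Then $Q_s$ is a loop in $U(\CC)$ based at a point $Q_0\in U_0$. Along it, the branch points $\pm P_s$ stay opposite one another on a small circle about $m$, and make one full turn.

Choose an isotopy $\phi_s$ of the torus, starting at the identity, which rotates the circle of radius $r$ about $m$ through the angle $2\pi s\,\theta(r)$. Here $\theta$ is continuous, equal to 1 for $r\leq\frac2{10}$ and to 0 for $r\geq\frac3{10}$. Then $\phi_s(\pm P_0)=\pm P_s$ and $\phi_s(O)=O$, and $\phi_1$ is a Dehn twist along the circle $\delta$ of radius $\frac14$ about $m$.

Away from $\Gamma_{\pm n}$, the map $\mathcal{C}\to E\times U$ is a covering. By homotopy lifting, $\phi_s$ lifts to a continuous family of homeomorphisms $\widetilde{\phi}_s\colon C_{Q_0}\to C_{Q_s}$ with $\widetilde{\phi}_0=\mathrm{id}$, first off the ramification points and then everywhere by continuity. The monodromy of our loop is induced by $\widetilde{\phi}_1$. Each $\widetilde{\phi}_s$ sends $(O,1)$ to $(O,1)$, so $\widetilde{\phi}_1$ is the unique lift of $\phi_1$ fixing this point.

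The circle $\delta$ encloses both branch points, whose local monodromies cancel. Its inverse image therefore consists of $n$ disjoint circles $g^id$, each mapping homeomorphically to $\delta$. The product of the corresponding Dehn twists along these circles lifts $\phi_1$ and fixes $(O,1)$, so it is $\widetilde{\phi}_1$. By \cite[Proposition 6.3]{primer}, it acts on homology by
\begin{equation}\label{twist}
\gamma\longmapsto \gamma\pm\sum_{i=0}^{n-1}(\gamma\cdot g^id)\,g^id,
\end{equation}
where the dot denotes the intersection number.

It remains to find the class of $d$. The circle $\delta$ misses $\alpha$, and it crosses $\beta$ twice, in opposite directions. The disc bounded by $\delta$ is cut by $\beta$ into two halves, each containing one branch point, so the boundary of either half has monodromy $g^{\pm1}$. It follows that the two crossings of $d$ lie on consecutive lifts of $\beta$. Replacing $d$ by a translate, we may take these to be $b$ and $gb$. We now know the intersection number of $d$ with every basis element, and conclude that $d=\pm(1-g)a$ in homology.

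Thus (\ref{twist}) fixes $a$. For $\gamma=b$ only $i=0$ and $i=n-1$ contribute, and
\[
b\longmapsto b\pm\big((1-g)-g^{-1}(1-g)\big)a=b\pm ca.
\]
After reversing the loop if necessary, this is the first matrix in (iii). Exchanging the two coordinates of $\RR^2$ gives the second, for a loop based at another point of $U_0$. Transport along a path in $U_0$ preserves $a$ and $b$, so both matrices occur at one base point and in one basis. This proves Theorem \ref{curvethm}. \qed

\section{The Prym variety $A_Q$}\label{prymsec}
For $Q\in U(\overline{\Q})$, let $J_Q$ be the Jacobian of $C_Q$. We define
\[
A_Q=\ker(1+\iota\colon J_Q\to J_Q)^0\quad\text{and}\quad F_Q=K(Q,\zeta_n+\zeta_n^{-1}),
\]
where the superscript denotes the identity component. We shall prove Theorem \ref{prymthm} with $A=A_Q$ and $F=F_Q$, for a suitable $Q$.

\subsection{Real multiplication}
Let $a,b$ be the basis of Theorem \ref{curvethm}.

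\begin{proposition}\label{rmprop}
The abelian variety $A_Q$ is an $R_n$-variety over $F_Q$, with
\[
H_1(A_Q(\CC),\Z)=R_na\oplus R_nb.
\]
For every prime $\ell$, its representation $\rho_{1,\ell}$ is that of $G_{F_Q}$ on $T_\ell E$.
\end{proposition}
\begin{proof}
The curve $C_Q$ and the maps $\pi$ and $\iota$ are defined over $K(Q)$, hence so is $A_Q$. Every element of $G_{F_Q}$ conjugates $g$ to $g^{\pm1}$, so the endomorphism $g+g^{-1}$ of $J_Q$ is defined over $F_Q$. It commutes with $\iota$ and therefore preserves $A_Q$. The adjoint of $g$ for the canonical polarisation of $J_Q$ is $g^{-1}$, so $R_n$ is self-adjoint for the induced polarisation of $A_Q$.

The homology of $A_Q$ is the kernel of $1+\iota$ on $\Z[G]a\oplus\Z[G]b$. By Theorem \ref{curvethm} (i),
\[
(1+\iota)(r_1a+r_2b)=(r_1-r_1^*)a+(r_2-r_2^*)b,
\]
so this kernel is $R_na\oplus R_nb$.

Finally, $\pi_*\colon T_\ell A_Q\to T_\ell E$ is $G_{F_Q}$-equivariant. Since $\pi g=\pi$, it sends $r_1a+r_2b$ to $\chi_1(r_1)\pi_*a+\chi_1(r_2)\pi_*b$. By Theorem \ref{curvethm} (ii), $\rho_{1,\ell}$ is thus the action on $T_\ell E$ in the basis $\pi_*a,\pi_*b$.
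\end{proof}

\subsection{Choosing the point}
We use Hilbert's irreducibility theorem in the following form \cite[Chapter 9]{lang}. If $L$ is a number field and $W$ is a connected finite \'etale cover of a non-empty open subscheme of $\mathbb{A}^1_L$, then the fibre of $W$ over $t$ is connected for infinitely many positive integers $t$.

\begin{proposition}\label{hilbertprop}
Let $L=K(\mu_{5n})$. There is a point $Q\in U(\overline{\Q})$ such that $K(Q)$ is totally real of degree at most 2 over $K$, and the image of $G_{L(Q)}$ in $\mathrm{Aut}(J_Q[5n])$ contains the image of $\pi_1(U(\CC),Q)$.
\end{proposition}
\begin{proof}
Write $E$ as $y^2=h(x)$, with $h\in K[x]$ a monic cubic. The $5n$-torsion of the relative Jacobian of $\mathcal{C}$ is finite \'etale over $U$. Let $W\to U_L$ be the connected Galois cover cut out by the action of $\pi_1^{\mathrm{et}}(U_L)$ on it.

The map $x$ makes $U$ an \'etale double cover of an open subscheme of $\mathbb{A}^1$. Applying Hilbert's theorem to the composite cover, we find arbitrarily large integers $t$ such that the fibre of $W$ over $Q=(t,\sqrt{h(t)})\in U(L(Q))$ is connected. For such $t$, the groups $G_{L(Q)}$ and $\pi_1^{\mathrm{et}}(U_L,Q)$ have the same image in $\mathrm{Aut}(J_Q[5n])$. The action of $\pi_1(U(\CC),Q)$ on $J_Q[5n]=H_1(C_Q(\CC),\Z/5n\Z)$ factors through the latter group. Finally, $h(t)$ is totally positive once $t$ is large, and then $K(Q)$ is totally real.
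\end{proof}

\subsection{Proof of Theorem \ref{prymthm}}
Take $Q$ as in Proposition \ref{hilbertprop}, and put $F=F_Q$ and $A=A_Q$. The field $F$ is the compositum of $K(Q)$ and $K(\zeta_n+\zeta_n^{-1})$, so it is totally real and abelian over $K$. By Proposition \ref{rmprop}, $A$ is an $R_n$-variety satisfying (i).

Let $\ell$ and $\zeta$ be as in (ii). We have $F(\mu_\ell)\subset L(Q)$ and $A[\ell]\subset J_Q[5n]$. By Proposition \ref{hilbertprop} and Theorem \ref{curvethm} (iii), the group $\rhobar_{\zeta,\ell}(G_{F(\mu_\ell)})$ contains
\[
\begin{pmatrix}1&\overline{c}\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\ \overline{c}&1\end{pmatrix},
\]
where $\overline{c}\in\overline{\F}_\ell$ is the image of $\chi_\zeta(c)=(1-\zeta)(1-\zeta^{-1})$. As $\zeta$ does not reduce to 1, we have $\overline{c}\neq0$. Each matrix therefore preserves exactly one line in $\overline{\F}_\ell^{\,2}$, and the two lines differ. Hence $\rhobar_{\zeta,\ell}$ is large. \qed

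\section{Further study}
The argument avoids the four modular curves of \cite{box}, so it does not recover Box's description of their quartic points, which covers fields that are not totally real as well. It would be interesting to obtain that description by hand.

Total reality of $K$ was needed only in order to apply Theorem \ref{liftthm}. Over CM fields, the lifting theorem of \cite{cn} has further local and residual hypotheses, and our shortcuts do not remove the work done in \cite{openai} to meet them.

\end{document}
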